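\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\begin{document}

\title{Planar spin networks and the volume conjecture for highly twisted links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We expand a planar trivalent spin network at $A=e^{\pi i/2N}$ as a coefficient of a product of vertex polynomials, and we bound its growth by the volumes of complex circle patterns. This bound is used to prove Kashaev's volume conjecture for all highly twisted knots and links. For every $d\geq2$, the conjecture holds for each link that has a prime, twist-reduced diagram with $d$ sufficiently long twist regions. There is no further condition on the diagram or on the directions of the twists.
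\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ka} Kashaev conjectured that his invariants $\langle L\rangle_N$ of a hyperbolic link $L$ satisfy
\[
\lim_{N\to\infty}\frac{2\pi}{N}\log|\langle L\rangle_N|=\Vol(S^3\setminus L).
\]
It was proven in \cite{MM} that $\langle L\rangle_N$ is the reduced colored Jones polynomial of the $N$-dimensional color at $A=e^{\pi i/2N}$. The conjecture motivated the head and the tail of the colored Jones polynomial \cite{DL}, whose study leads to planar skein elements built from Jones-Wenzl idempotents. Hajij \cite{Ha} evaluated such elements by expanding their bubbles one after another. A general planar element has no bubble, and recoupling turns it into an oscillating multiple sum. The known cases of the conjecture avoid such sums. They include knots with at most seven crossings \cite{O1,OY,O2}, twist knots \cite{CZ}, double twist knots \cite{Mu}, and, for odd $N$, augmented links assembled from regular ideal octahedra \cite{vdV}. The recent results on Dehn fillings at the Chen-Yang root of unity \cite{Sh,MWYY} also start from octahedra. Conjectures on the growth of general planar networks appear in \cite{CGV,Be}.

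Here we prove the conjecture for every link whose twist regions are long enough, whatever the underlying polyhedron is. Fusing the two strands of each twist region writes $\langle L\rangle_N$ in terms of planar spin networks and their derivatives with respect to the colors. The colors near the middle of their range produce the expected term. The difficulty is to bound the remaining colors, where the derivatives are alternating sums. We show that the singularities of a generating function of these sums are limits of critical values. Some of the limits lie at infinity and do not come from representations, so volume rigidity does not apply to them. However, a network can be cut open at any edge, and we prove that a singularity seen from every cut does come from a representation.

Several ideas come from earlier work. The degree count in Theorem \ref{expansion} is modeled on Yokota's reduction of Kashaev's state sum \cite{Yo}. The function that governs its terms is the circle pattern functional of \cite{Ri1,BS}, whose relation to quantum dilogarithms appears in \cite{BMS}. We use Pham's method for exponential integrals \cite{Ph} on generating functions of the kind proposed in \cite{Ga}. In the last section we use Poisson summation as in \cite{O1} and perturbed colors as in \cite{Mu}. The leading Fourier modes cancel there, as they do in \cite{CZ,Sh}.

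\subsection{Plan of the paper}
Section \ref{background} collects the skein theory and the geometry that we need, and section \ref{results} states the main results. In section \ref{recursive}, we prove the expansion formula and a recursive formula for spin networks. In section \ref{patterns}, we study complex circle patterns. In section \ref{growth}, we use them to bound the growth of a spin network. In section \ref{applications}, we apply the bound to highly twisted links.

\section{Skein theory and augmented links}\label{background}

Fix $N\geq 2$ and write $n=N-1$, $\hbar=\pi/N$, $\zeta^x=e^{i\hbar x}$ and $\{x\}=2\sin\hbar x$. Thus $\zeta=A^2$. For $m\in\C$ and $0\leq k\leq n$ put
\[
\{k\}!=\{1\}\cdots\{k\},\qquad \qb mk=\frac{\{m\}\{m-1\}\cdots\{m-k+1\}}{\{k\}!}.
\]
We will use the identities
\begin{equation}\label{sines}
\{N-x\}=\{x\},\qquad \{k\}!\{n-k\}!=N,\qquad \prod_{r=0}^{n}\{x+r\}=2\sin\pi x .
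\end{equation}

We need to perturb the Jones-Wenzl idempotent $f^{(n)}$, so we work with the unrolled quantum group of $sl_2$. See \cite{GPT,CGP} for details. For $\beta\in\C$ let $V_\beta$ be the space of functions $\psi$ of a \textit{weight} $\mu=k+(\beta-n)/2$, where $k=0,\dots,n$, with the operators
\begin{equation}\label{EF}
(E\psi)(\mu)=\{k\}\psi(\mu-1),\qquad (F\psi)(\mu)=\{k+1+\beta\}\psi(\mu+1),\qquad K=\zeta^{2\mu}.
\end{equation}
On a tensor product $X=E,F$ acts by $X\otimes K^{1/2}+K^{-1/2}\otimes X$. Up to rescaling of $E$ and $F$, this is the standard module of highest weight $n+\beta$. Its dual is $V_{-\beta}$. A cap or a cup with weights $(\mu,-\mu)$ has the value $\zeta^{-n\mu}$, which corresponds to the standard pivotal element $K^{1-N}$. We normalize the Casimir element to act on $V_\beta$ by $\cos\hbar\beta$. The following facts are known.
\begin{enumerate}
\item[(Q1)] The module $V_0$ is the image of $f^{(n)}$. A link $L$, colored by $V_0$ and cut open at one point, evaluates to $\langle L\rangle_N$ times a root of unity \cite{MM}.
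\item[(Q2)] Cut a closed ribbon graph at an edge colored by $V_\beta$, $\beta\notin\Z$. The resulting scalar, multiplied by $\{\beta\}/\sin\pi\beta$, does not depend on the edge \cite{GPT}.
\item[(Q3)] If $2\varepsilon\notin\Z$, then $V_\varepsilon\otimes V_\varepsilon$ is the sum of the $V_\beta$ with $\beta=2\varepsilon+n-2s$, $0\leq s\leq n$. The braiding acts on $V_\beta$ by $(-1)^s\zeta^{(n+\varepsilon)^2/2+s(s-1)-2s(n+\varepsilon)}$. This is $\zeta^{\beta^2/4}$ times a power of $\zeta$ independent of $s$.
\item[(Q4)] Every endomorphism of $V_0\otimes V_0$ is a polynomial in the Casimir. Indeed, this module is a sum of indecomposable projectives with distinct Casimir eigenvalues, and the Casimir generates the endomorphisms of each summand (see \cite{CGP}).
\end{enumerate}

Let $\Gamma\subset S^2$ be a $3$-connected trivalent graph, and orient its set of edges $\E$. A vector $\beta\in\C^\E$ changes sign on an edge when that edge is reversed. It is a \textit{cycle} if the three outgoing values add up to zero at each vertex. A \textit{corner} $c$ is a vertex $v$ together with a face $p$ containing it. We then write $c\in v$ and $c\in p$.

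\begin{definition}
Let $\beta_1,\beta_2,\beta_3$ be the values of $\beta$ on the edges leaving $v$. We call $\beta$ a \textit{coloring} if
\[
s_v=\tfrac12(n-\beta_1-\beta_2-\beta_3)\in\{0,1,\dots,n\}
\]
for every $v$. For the corner $c$ opposite to the $i^{th}$ edge put $m_c=s_v+\beta_i$. Assign a variable $x_p$ to each face. The \textit{vertex polynomial} is
\[
Q_v=\sum_{k_1+k_2+k_3=s_v}\ \prod_{i=1}^3\qb{m_i}{k_i}x_i^{k_i},
\]
where $i$ runs over the corners at $v$ and $x_i$ is the variable of the face containing that corner.
\end{definition}

Note that $\sum_{c\in v}m_c=n+s_v$. When we cut $\Gamma$ at an edge $e$, the two faces along $e$ and their corners are called \textit{outer}, and the others are called \textit{inner}. Write $Z_e(\beta)$ to denote the coefficient of $\prod_{p\text{ inner}}x_p^n$ in $\prod_vQ_v$. Thus
\begin{equation}\label{statesum}
Z_e(\beta)=\sum_{k}\ \prod_{c\text{ inner}}\qb{m_c}{k_c},\qquad k_c\geq0,\quad\sum_{c\in v}k_c=s_v,\quad\sum_{c\in p}k_c=n .
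\end{equation}

Now let $L$ have a connected, prime, twist-reduced diagram with $d\geq2$ twist regions, in the sense of \cite{FP}. Replace each twist region by a \textit{twist edge} running along its axis, with a trivalent vertex at each end. We obtain a graph $\Gamma$ with $2d$ vertices, $3d$ edges and $d+2$ faces. Let $a_e$ be the signed number of crossings in the region $e$. The augmented link is obtained by encircling each twist region and removing its full twists. The next theorem builds on a construction of Agol and D. Thurston.

\begin{theorem}(D. Futer, J. Purcell \cite[Section 2]{FP})\label{augmented}
The complement of the augmented link is hyperbolic. It is glued from two copies of a convex right-angled ideal polyhedron $P$. The white faces, the shaded triangles and the ideal vertices of $P$ correspond to the faces, the vertices and the edges of $\Gamma$. The complement of $L$ is obtained by filling each crossing circle along $\mathbf w\pm a_e\mathbf s$, where $\mathbf w$ and $\mathbf s$ are the steps along a white and a shaded face in its cusp.
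\end{theorem}

The sign depends only on the convention for positive crossings. Two white faces of $P$ share at most one vertex, so $\Gamma$ is $3$-connected. From now on $\Gamma$ and $P$ arise in this way. We also need volume rigidity. The volume of a representation is computed by straightening an ideal cell decomposition, using any equivariant placement of its vertices on the sphere at infinity.

\begin{theorem}(S. Francaviglia \cite{Fr}, S. Francaviglia and A. Savini \cite{FS})\label{rigidity}
Let $X$ be an oriented cusped hyperbolic $3$-manifold of finite volume. Every $\rho:\pi_1X\to PSL_2(\C)$ satisfies $|\Vol\rho|\leq\Vol X$. If $|\Vol\rho_j|\to\Vol X$, then the $\rho_j$ converge to the holonomy of $X$ after conjugation by isometries of $\mathbb H^3$.
\end{theorem}

\section{Main results}\label{results}

The first result expands an arbitrary planar spin network.

\begin{theorem}(The expansion formula)\label{expansion}
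With the vertices of Lemma \ref{invariant}, the spin network $(\Gamma,\beta)$ cut at $e$ evaluates to $N^dZ_e(\beta)$. Hence, if no color is an integer, the number $\{\beta_e\}Z_e(\beta)/\sin\pi\beta_e$ does not depend on $e$.
\end{theorem}

The main work of the paper is the following bound.

\begin{theorem}(The volume gap)\label{gap}
Let $b^*\in\R^\E$ be nonzero and supported on the twist edges. Consider a sequence of colorings with $N\to\infty$, $\hbar\beta\to b^*$ and $\im\beta$ bounded. Then, for every cut $e$,
\[
\limsup\ \hbar\log|Z_e(\beta)|<\Vol P .
\]
\end{theorem}

Our application of the previous theorem is the volume conjecture.

\begin{theorem}(The volume conjecture for highly twisted links)\label{main}
For every $d\geq2$ there is a constant $C(d)$ with the following property. Let $L$ have a connected, prime, twist-reduced diagram with $d$ twist regions, each containing at least $C(d)$ crossings. Then $L$ is hyperbolic, and there is a number $\omega(L)>0$ such that
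\[
|\langle L\rangle_N|\sim\omega(L)\,N^{3/2}\exp\Big(\frac{N}{2\pi}\Vol(S^3\setminus L)\Big),\qquad N\to\infty .
\]
\end{theorem}

\begin{remark}
We do not estimate $C(d)$, and we do not identify the phase of $\langle L\rangle_N$. For fixed $d$, the theorem covers a proportion tending to one of the prime, twist-reduced diagrams with $d$ twist regions, counted by crossing number.
\end{remark}

\section{The expansion formula and a recursive formula}\label{recursive}

In this section we show that the vertex polynomials define invariant vectors. Then we find relations among the values of $Z_e$ at nearby colorings.

The polynomial $G_m(x)=\sum_{k\leq n}\qb mkx^k$ satisfies Pascal's rule
\begin{equation}\label{pascal}
G_{m+1}(x)\equiv(1+\zeta^{\mp m}x)\,G_m(\zeta^{\pm1}x)\pmod{x^N},
\end{equation}
and $Q_v$ is the coefficient of $t^{s_v}$ in $\prod_iG_{m_i}(tx_i)$. We describe weights by \textit{heights} $H_p$ on the faces. The weight of a strand is the height on its right minus the height on its left, and $x_p=\zeta^{2H_p}$. Draw a vertex with its three legs pointing up. Let the $i^{th}$ leg have color $\beta_i$ and lie between the faces $i-1$ and $i$, where face $3$ is face $0$. Define
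\[
\psi_v=x_0^{\,n}\,(x_0x_1x_2)^{-n/2}\prod_{i=1}^3(x_{i-1}x_i)^{\beta_i/4}\;Q_v(x_0,x_1,x_2).
\]
This has degree zero, so it is a function of three weights $\mu_i$ with sum zero. Put $M_i=(m_{i-1}+m_i)/2=(n-\beta_i)/2$. The index of the $i^{th}$ leg in (\ref{EF}) is $k_i=\mu_i+M_i$, and $\sum k_i=n+s_v$.

\begin{lemma}\label{invariant}
(1) As a function of arbitrary complex weights, $\psi_v$ is annihilated by the difference operators $E$ and $F$.

(2) If the $k_i$ are integers whose residues in $\{0,\dots,n\}$ modulo $N$ add up to $s_v-1$, then $Q_v=0$.

(3) The function $\psi_v$ restricts to an invariant vector of $V_{\beta_1}\otimes V_{\beta_2}\otimes V_{\beta_3}$.
\end{lemma}

\begin{proof}
(1) Put $(y_0,y_1,y_2,y_3)=(\zeta^{-1}x_0,x_1,x_2,\zeta x_0)$. Up to a nonzero factor, $E\psi_v$ equals
\[
\sum_{i=1}^3\phi_i\Big(\frac{\zeta^{M_i}}{y_{i-1}}-\frac{\zeta^{-M_i}}{y_i}\Big)Q_v(x_0,\zeta^{\pm1}x_1,\zeta^{\pm1}x_2),\qquad \frac{\phi_{i+1}}{\phi_i}=\zeta^{-M_i-M_{i+1}}.
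\]
Here the sign at $x_j$ is positive exactly when $j<i$. Replace $Q_v$ by its generating function and write the bracket as
\[
\zeta^{M_i}\big(y_{i-1}^{-1}+t\zeta^{-m_{i-1}}\big)-\zeta^{-M_i}\big(y_i^{-1}+t\zeta^{m_i}\big).
\]
By (\ref{pascal}) the sum telescopes to
\[
x_0^{-1}\big(\phi_1\zeta^{M_1+1}B(t/\zeta)-\phi_3\zeta^{-M_3-1}B(\zeta t)\big),\qquad B(t)=G_{m_0+1}(tx_0)G_{m_1}(tx_1)G_{m_2}(tx_2).
\]
The coefficients of $t^{s_v}$ in the two terms have ratio $\zeta^{2s_v-2-2\sum M_i}=\zeta^{-2N}=1$, so they cancel. The equation for $F$ is the same with $\zeta$ inverted.

(2) Otherwise choose such residues with $Q_v\neq0$ and with $k_1$ maximal. The equation $E\psi_v=0$ at $(k_1+1,k_2,k_3)$ then has exactly one nonzero term, because $\{0\}=0$ and $1\leq k_1+1\leq n$. This is impossible.

(3) The terms of (1) that leave the range $0\leq k_i\leq n$ vanish. For $E$ they contain $\{0\}$, and for $F$ they vanish by (2).
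\end{proof}

\begin{proof}[Proof of Theorem \ref{expansion}]
The factors $(x_{i-1}x_i)^{\beta_i/4}$ cancel between the two ends of each edge. The remaining monomials, from vertices, caps and cups, assign $x_p^{-n/2}$ to each convex extremum of a face $p$ and $x_p^{n/2}$ to each concave one. In particular the vertex is unchanged by rotation. An inner face is a disk, so it receives $x_p^{-n}$, and an outer face receives $1$. Hence the network is the sum of
\[
\prod_{p\text{ inner}}x_p^{-n}\prod_vQ_v
\]
over the inner heights for which every weight is in its range.

We may sum over all inner heights modulo $N$ instead. Indeed, the three residues at $v$ add up to $n+s_v-N$, $n+s_v$ or $n+s_v+N$. The two residues on an edge add up to $n$, and $3dn=\sum_v(n+s_v)$. So either the middle value occurs at every vertex, or the term vanishes by Lemma \ref{invariant}(2).

The new sum selects the monomials of $\prod Q_v$ in which each inner exponent is congruent to $n$ modulo $N$, and multiplies them by $N^d$. The total degree is $\sum s_v=dn$ and there are $d$ inner faces. Thus the only such monomial is $\prod x_p^n$. The last assertion follows from (Q2).
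\end{proof}

Now fix a corner of $v$, with variable $x$ and parameter $m_0$. Let $\beta$ and $\beta'$ be the outgoing colors of the edges that separate it from the corners $1$ and $2$, respectively. For $j=\pm1$ put $\rho^j=x_1+\zeta^{j\beta}x$ and $\rho'^j=x_2+\zeta^{j\beta'}x$. Write $Q^{\pm\pm}$ for the vertex polynomial with colors $\beta\pm1$, $\beta'\pm1$ on these two edges.

\begin{lemma}\label{contiguous}
We have
\begin{align*}
\sum_j\frac jx\,Q(\zeta^jx)&=i\{m_0\}Q^{++},\\
\sum_j\frac jx\,\rho^jQ(\zeta^jx)&=i\{m_2\}Q^{-+},\\
\sum_j\frac jx\,\rho^j\rho'^jQ(\zeta^jx)&=i\{s_v+1\}Q^{--}.
\end{align*}
If $s_v=0$ the first sum is zero. If $s_v=n$ the third sum is a combination of $x^N$, $x_1^N$ and $x_2^N$.
\end{lemma}

\begin{proof}
The first formula says that $\{k\}\qb{m_0}k=\{m_0\}\qb{m_0-1}{k-1}$. For the others we may assume that the colors are generic. Compare the coefficients of $x^kx_1^{k_1}x_2^{k_2}$ and divide by $\qb{m_0}k\qb{m_1}{k_1}\qb{m_2}{k_2}$. Put $r_i=m_i-k_i+1$. The second formula becomes
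\begin{equation}\label{ptolemy}
\{y-w\}\{z\}+\{y+z\}\{w\}=\{y\}\{z+w\}
\end{equation}
with $(y,z,w)=(r_2-1,r_1,k_1)$. In the third formula, the three terms of $\rho^j\rho'^j$ that contain $x_1$ or $x_2$ give
\[
\frac{\{r_1-k_2\}\{k_1\}}{\{r_1\}}+\frac{\{r_2-k_1\}\{k_2\}}{\{r_2\}}+\frac{\{r_1+r_2\}\{k_1\}\{k_2\}}{\{r_1\}\{r_2\}}=\{k_1+k_2\}.
\]
What remains is (\ref{ptolemy}) with $(y,z,w)=(n-m_0,k,k_1+k_2)$.
\end{proof}

\begin{proposition}\label{push}
Fix a cut, a vertex $u$ and $\delta>0$, and let $N$ be large. Suppose that all $\{\beta_e\}$ and $\{m_c\}$ of a real coloring have modulus at least $\delta$, and that $0\leq s_u\pm1\leq n$. Then $Z(\beta)$ is a linear combination of boundedly many values $Z(\beta')$, where $\beta'-\beta$ is a bounded integer vector,
\[
s'_u=s_u\pm1,\qquad |s'_v-s_v|\leq1\ \text{ for all }v .
\]
The coefficients are $O_\delta(1)$ for the upper sign and $O_\delta(1/\{s_u\})$ for the lower sign.
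\end{proposition}

\begin{proof}
Choose an inner face at $u$, with variable $x$. Let an edge of this face have the colors $\beta$ and $-\beta$ at its two ends, and let $\rho^j$ and $\bar\rho^{\,j}$ be the corresponding linear forms. Then
\[
\rho^j-\bar\rho^{\,j'}=\delta_{jj'}\,ij\{\beta\}x .
\]
Let $\Pi$ be the product of the vertex polynomials along an arc of the boundary of the face. Let $\varphi^j$ be either $1$ or the product of the forms $\rho^j$ of the two boundary edges that leave the arc. Insert the previous identity on each edge of the arc and apply Lemma \ref{contiguous}. This expands
\[
\mathcal D\Pi=\sum_j\frac jx\,\varphi^j\,\Pi(\zeta^jx)
\]
into products of vertex polynomials. In each product the colors on the arc change by $\pm1$. The two outgoing colors at its ends are both raised by one if $\varphi^j=1$, and are both lowered by one otherwise.

Divide the vertices of the face into two arcs. The first consists of $u$ and a neighbor $v$, and has product $\Pi_1$. The second has product $\Pi_2$. On each of the two edges between the arcs, take outgoing colors with sum $-1$ if $\varphi^j=1$, and with sum $1$ otherwise. Substitute $x\mapsto\zeta^{-j}x$ in the $j^{th}$ term and use $\zeta^{N}=-1$. We find that
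\[
(\mathcal D\Pi_1)\,\Pi_2\quad\text{and}\quad\Pi_1\,(\mathcal D\Pi_2)
\]
have the same coefficient of $x^n$. Multiplying by the other vertex polynomials gives a linear relation among values of $Z$. Terms divisible by an $N^{th}$ power do not contribute to it.

In exactly one term of this relation the number $s_u$ differs from its value in $\Pi_1$. It is smaller by one in the first case and larger by one in the second. Choose the colors so that this term is $Z(\beta)$, and solve for it. The bounds are read from Lemma \ref{contiguous}.
\end{proof}

\section{Complex circle patterns}\label{patterns}

For $b\in\C^\E$ put $\sigma_v=(\pi-b_1-b_2-b_3)/2$ and $\theta_c=\sigma_v+b_i$. These are the limits of $\hbar s_v$ and $\hbar m_c$ when $\hbar\beta\to b$. We call $b$ \textit{regular} if all $\sin b_e$, $\sin\theta_c$ and $\sin\sigma_v$ are nonzero.

\subsection{Patterns and their volumes}
We complexify the inversive plane to $\mathbb P^1\times\mathbb P^1$, with coordinates $(z,\tilde z)$. The real plane is $\tilde z=\bar z$. A \textit{circle} is the graph of a M\"obius map. We build patterns from a regular $b$ and from nonzero numbers $\lambda_c$, one for each corner. For real positive data the construction below describes an ideal polyhedron with dihedral angles $\theta_c$ and lambda lengths $\lambda_c$. The formulas are rational in $e^{i\theta_c}$ and $\lambda_c$. So they make sense for complex data, and local identities valid for real data remain valid.

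At a vertex $v$ take a circle $g_v$ and three points $z_e$ on it, one for each edge at $v$. For each corner $c=(v,p)$, take the circle $g_p$ through the two adjacent points that meets $g_v$ at the angle $\theta_c$. If $c_1$ is the corner opposite to $e$, put
\[
h_{v,e}=\frac{\lambda_{c_1}}{\lambda_{c_2}\lambda_{c_3}},\qquad S_{v,e}=\frac{\sin\theta_{c_1}}{\sin\theta_{c_2}\sin\theta_{c_3}} .
\]
Let $e$ run from $v$ to $v'$ between the faces $p$ and $p'$. To glue the figures at $v$ and $v'$, send $z_e$ to infinity. We require the lines $g_v,g_p,g_{v'},g_{p'}$ to bound a quadrilateral with the given angles and with sides $h_{v,e}$ and $h_{v',e}$ on $g_v$ and $g_{v'}$. Its side on $g_p$ is then
\begin{equation}\label{side}
h_{p,e}=\frac{h_{v,e}\sin\theta_{(v,p')}-h_{v',e}\sin\theta_{(v',p')}}{\sin b_e}.
\end{equation}
The gluing depends only on $b$ and on the ratios $h_{v',e}/h_{v,e}$. We record these ratios by a vector $\ell\in\C^\E$ with
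\begin{equation}\label{twist}
e^{2\ell_e}=\frac{h_{v',e}\,S_{v,e}}{h_{v,e}\,S_{v',e}} .
\end{equation}
By Ptolemy's relation, the holonomy around a face $p$ is the projective monodromy of the equation
\begin{equation}\label{hill}
h_{p,e}\,\xi_e=\frac{\xi_{e^-}}{\lambda_{(v,p)}}+\frac{\xi_{e^+}}{\lambda_{(v',p)}},
\end{equation}
where $e^-$ and $e^+$ are the edges of $p$ that meet $e$ at $v$ and at $v'$.

If all these holonomies are trivial, then $(b,\ell)$ defines a \textit{pattern with angles $b$}. It has a circle $g_p$ for each face, and the two circles along an edge meet in $z_e=z_e^+$ and in a second point $z_e^-$. The systems $(g_p)$, modulo $PSL_2\times PSL_2$, form an irreducible variety of dimension $3(d+2)-6=|\E|$.

Fix a cut $e_0$ and put $\infty=z_{e_0}^-$. We call the pattern \textit{generic} if the following conditions hold.
\begin{itemize}
\item The points $z_e^\pm$ are distinct in both coordinates.
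\item The point $\infty$ lies on no $g_v$ and on no inner $g_p$.
\item At each vertex the three matrices $g_p$ have nonzero Gram determinant for the quadratic form $\det$, and no $g_p^{-1}g_{p'}$ is an involution.
\end{itemize}
Since $\Gamma$ is $3$-connected, these conditions exclude only a proper subvariety.

In the Euclidean geometry determined by $\infty$, let $\alpha_c$ be the angle of the triangle at $v$ opposite to its side on $g_p$. Put $\kappa_c=\theta_c-\alpha_c$. Then $2\alpha_c$ and $2\kappa_c$ are the central angles of that side in $g_v$ and in $g_p$. Let $D$ be the Bloch-Wigner dilogarithm and define
\[
\Phi=\frac12\sum_c\Big(D(e^{2i\kappa_c})+D(e^{2i\alpha_c})-D(e^{2i\theta_c})\Big).
\]

\begin{lemma}\label{geometricgap}
Let $b^*\neq0$ be real and supported on the twist edges, with all $|b_e^*|\leq\pi$. There are a number $\Phi^*<\Vol P$ and a complex neighborhood of $b^*$ such that $\Phi\leq\Phi^*$ for every generic pattern with angles in that neighborhood.
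\end{lemma}

\begin{proof}
Take a sequence of generic patterns with $b\to b^*$. Triangulate the white faces of $P$. Let $I^\pm$ be the signed volume of $P$ with its vertices at the first coordinates of the points $z_e^\pm$, minus the signed volume for the second coordinates.

The sum $\sum_{c\in p}D(e^{2i\kappa_c})$ is the volume of the bipyramid over the face $p$ with apexes at $\infty$ and at the center of $g_p$. The map $g_p$ takes the center to $\infty$. Hence the sum is the volume of the cone from $\infty$ over $p$ in the first coordinate, minus that in the second. This also holds for the outer faces, where both sides vanish, and for the triangles with the angles $\alpha_c$. At $b^*$ the angles $\theta_c$ at the two ends of a twist edge are supplementary, so $\sum_cD(e^{2i\theta_c})\to0$. Therefore $2\Phi=I^++o(1)$.

Next we show that $I^--I^+\to0$. The difference is a sum of prisms over the boundary triangles. The prisms over a white face cancel between the two coordinates, since $g_p$ carries the one to the other. Consider the triangles at the ends of a twist edge $e$.
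\begin{itemize}
\item Suppose $|b_e^*|<\pi$. Then $z^-$ tends to $z^+$ on the four adjacent edges. Each prism tends to a tetrahedron with the edge $z_e^+z_e^-$ and shape $e^{\pm ib_e^*}$. The two tetrahedra have opposite orientations and cancel.
\item Suppose $|b_e^*|=\pi$. Then $e^{2i\theta_c}\to1$ at all six corners. Normalize the three points of a triangle to $0,1,\infty$ in both coordinates. Its three maps $g_p$ tend to the identity, and any two of its six points $z^\pm$ lie on a common $g_p$. So corresponding cross-ratios in the two coordinates have ratio tending to $1$, and the contribution tends to zero.
\end{itemize}

At each vertex let $r_v$ be the matrix orthogonal to the three adjacent $g_p$. It is invertible. Each $g_p^{-1}r_v$ has trace zero, so it is an involution, and it conjugates $g_p^{-1}g_{p'}$ to its inverse. Regard $g_p$ and $r_v$ as involutions of $\mathbb P^1\sqcup\mathbb P^1$ that exchange the two spheres. Then $g_p$ commutes with $r_v$ at each corner. On the adjacent edges, $g_p$ preserves $z_e^+$ and $z_e^-$, while $r_v$ exchanges them. We obtain an action of the reflection group of $P$.

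The words with an even number of white letters and an even number of shaded letters form the fundamental group of an oriented hyperbolic manifold made of four copies of $P$. The action restricts to a representation $\rho$ of this group. Two copies of $P$ have their vertices at the $z^+$ and two at the $z^-$. Hence
\[
\Vol\rho=I^++I^-=4\Phi+o(1).
\]

Suppose $\limsup\Phi\geq\Vol P$. By Theorem \ref{rigidity}, a subsequence of the $\rho$ converges, up to conjugation, to the representation given by $P$ itself, where $b=0$. At a vertex, lift the three elements $g_p^{-1}g_{p'}$ to $SL_2(\C)$ with product $1$. The product of their traces is a fixed nonzero multiple of $\cos b_1\cos b_2\cos b_3$. Thus $\cos b_e^*=1$ for every $e$, which contradicts $b^*\neq0$.
\end{proof}

\subsection{Approximate solutions}
The critical point equations of the sum (\ref{statesum}) will hold only in a limit.

\begin{definition}\label{limitpoint}
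A pair $(b,\ell)$ with $b$ regular is a \textit{limit point} for a cut if there is a sequence of the following data. The data are angles tending to $b$, numbers $\kappa_c,\alpha_c\in\C\setminus\pi\Z$ at the inner corners, and numbers $x_p,t_v\in\C^*$ at the inner faces and the vertices. At the outer corners we put $\kappa_c=0$ and $\alpha_c=\theta_c$, and at the outer faces $x_p=0$. We require:
\begin{enumerate}
\item[(i)] $\kappa_c+\alpha_c-\theta_c$, $\ \sum_{c\in p}\kappa_c-\pi$ for inner $p$, and $\sum_{c\in v}\alpha_c-\pi$ tend to zero modulo $2\pi$;
\item[(ii)] $\sin\kappa_c/(x_pt_v\sin\alpha_c)\to1$ at each inner corner $c=(v,p)$;
\item[(iii)] the last error in (i) is $o(\max_{c\in v}|\sin\alpha_c|)$;
\item[(iv)] for $\lambda_c=t_v\sin\alpha_c$, the right side of (\ref{twist}) tends to $e^{2\ell_e}$.
\end{enumerate}
\end{definition}

The data themselves need not converge. By (i) and (ii), every corner satisfies
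\begin{equation}\label{curvature}
x_pt_v=\sin\theta_c\cot\alpha_c-\cos\theta_c+o(1+|\cot\alpha_c|).
\end{equation}

\begin{lemma}\label{closing}
If $(b,\ell)$ is a limit point for every cut, then it defines a pattern.
\end{lemma}

\begin{proof}
Fix a face $p$ and cut at one of its edges. Let $e$ be any edge of $p$, with $v,v',p'$ as in (\ref{side}). Write $\lambda=\lambda_{(v,p)}$, $\theta=\theta_{(v,p)}$ and $\alpha=\alpha_{(v,p')}$. By (i),
\[
\lambda h_{v,e}=\sin\theta\cot\alpha+\cos\theta+o(1+|\cot\alpha|).
\]
We have $\theta+\theta_{(v,p')}=\pi-b_e$. Together with (\ref{curvature}) this gives
\begin{equation}\label{outer}
h_{v,e}\sin\theta_{(v,p')}=x_{p'}+\frac{\sin b_e}{\lambda}+o\big(|h_{v,e}|+|\lambda|^{-1}\big).
\end{equation}
The same formula holds at $v'$ with $-b_e$ in place of $b_e$. Subtracting, we see that $\xi\equiv1$ solves (\ref{hill}) up to these errors.

Equation (\ref{hill}) and its errors are unchanged if we multiply $\xi_e$, and the four $\lambda_c$ next to $e$, by a common number. Use this freedom to make $h_{v,e}=1$ at the initial vertex of each edge. By (iv), all $h_{v,e}$ then have nonzero limits, and along a subsequence so do all $\lambda_c$. Divide $\xi$ by its largest entry and pass to the limit. We obtain a nonzero periodic solution of (\ref{hill}). The monodromy has determinant one, so it is unipotent.

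Let $e$ and $e'$ be the two edges of $p$ at a vertex $v$, both oriented away from $v$. If the cut is $e$, then $x_{p'}=0$ in (\ref{outer}). So the periodic solution satisfies the first of the equations
\[
\frac{\xi_{e'}}{\lambda\,\xi_e}=h_{v,e}\frac{\sin(\sigma_v+b_{e'})}{\sin b_e},\qquad
\frac{\xi_{e}}{\lambda\,\xi_{e'}}=h_{v,e'}\frac{\sin(\sigma_v+b_e)}{\sin b_{e'}} .
\]
If the cut is $e'$, it satisfies the second. The two cuts give the same numbers $h$, and the same $\lambda_c$ up to signs, which do not affect the projective monodromy. We have $\lambda^2h_{v,e}h_{v,e'}=1$ and
\[
\sin(\sigma_v+b_e)\sin(\sigma_v+b_{e'})-\sin b_e\sin b_{e'}=\sin\sigma_v\sin\theta\neq0 .
\]
So the two equations describe different fixed points. A unipotent M\"obius map with two fixed points is trivial.
\end{proof}

\begin{lemma}\label{convergence}
Suppose that a limit point for the cut $e_0$ defines a generic pattern. Then the $\alpha_c$ and $\kappa_c$ of Definition \ref{limitpoint} converge modulo $\pi$ to those of the pattern.
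\end{lemma}

\begin{proof}
At an end of $e_0$ two corners are outer, and the assertion follows from (i). At any other vertex, change an angle with the largest $|\sin\alpha_c|$ so that $\sum_{c\in v}\alpha_c\equiv\pi$ exactly. By (iii), this multiplies $\sin\alpha_c$ by $1+o(1)$. So (iv) and (\ref{curvature}) remain true.

Let $\alpha,\theta$ and $\alpha',\theta'$ belong to the two corners of $v$ along an edge $e$. Then $t_vh_{v,e}=\cot\alpha+\cot\alpha'$. Hence $(x_p:x_{p'}:h_{v,e})$ is the image of $(\cot\alpha:\cot\alpha':1)$ under a matrix tending to
\[
\begin{pmatrix}\sin\theta&0&-\cos\theta\\0&\sin\theta'&-\cos\theta'\\1&1&0\end{pmatrix},
\]
whose determinant is $\sin b_e\neq0$. The same holds at the other end $v'$, and $h_{v',e}/h_{v,e}$ converges. Thus the projective point at $v'$ is obtained from the one at $v$ by a convergent sequence of projective automorphisms. The angles of the pattern obey the limiting rule, with $1/x_p$ and $t_v$ the radii of $g_p$ and $g_v$. By genericity its triangles are nondegenerate. So convergence at $v$ implies convergence at $v'$, and $\Gamma$ is connected.
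\end{proof}

\section{The growth of a spin network}\label{growth}

In this section we prove Theorem \ref{gap}. Let $\beta^*$ be $1$ on the twist edges and $0$ elsewhere. Every real coloring belongs to a class $n\beta^*+\gamma+2\Z^\E$, where $\gamma$ is a real cycle. We first treat regular colorings.

\begin{proposition}\label{regular}
Let $b^0$ be real and regular, with all $\sigma_v\in(0,\pi)$. Suppose that $\Phi\leq\Phi^*$ for all generic patterns with angles near $b^0$. Let $\gamma$ be a real cycle with no integer entry. Then
\[
\limsup\ \hbar\log|Z_e(\beta)|\leq\Phi^*
\]
for colorings in the class of $\gamma$ with $\hbar\beta\to b^0$.
\end{proposition}

Choose a closed ball $U\subset\C^\E$ about $b^0$ in which the angles are regular, $0<\re\sigma_v<\pi$, and the hypothesis holds. Choose a smooth cutoff $\chi$ supported in $U\cap\R^\E$ and equal to $1$ near $b^0$. Put $b=\hbar(\beta+\beta^*-\gamma)$. For a large constant $M$ and for $u\in\R^\E$, define
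\[
F_N(u)=\sum_\beta\chi(b)\,\{\beta_e\}Z_e(\beta)\,e^{(-M(b-b^0)^2+iu\cdot b)/\hbar},\qquad
\mathcal G(t)=\sum_NF_N(u)\,e^{-Nt/\pi},
\]
where $\beta$ runs over the class of $\gamma$ and $N$ is large. By Theorem \ref{expansion}, a change of the cut multiplies $F_N$ by a constant and possibly by $(-1)^N$. Hence the singularities of $\mathcal G$, taken modulo $i\pi^2$, do not depend on the cut.

\subsection{Critical values}
Let $\Lambda$ be the Lobachevsky function, continued as a multivalued function with $\Lambda'(x)=-\log(2\sin x)$. On every branch
\begin{equation}\label{BW}
\re\Lambda(x)+\im x\,\im\Lambda'(x)=\tfrac12D(e^{2ix}).
\end{equation}
To the data of Definition \ref{limitpoint} we assign
\begin{align*}
V=&\sum_{c\text{ inner}}\Big(\Lambda(\kappa_c)+\Lambda(\alpha_c)-\Lambda(\theta_c)-(\kappa_c+\alpha_c-\theta_c)\Lambda'(\alpha_c)\Big)\\
&+\sum_{p\text{ inner}}\Big(\sum_{c\in p}\kappa_c-\pi\Big)\log x_p+\sum_v\Big(\sum_{c\in v}\kappa_c-\sigma_v\Big)\log t_v+i\pi\nu\cdot b,\qquad\nu\in\Z^\E .
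\end{align*}
We allow all lifts and branches for which the errors in (i), and the logarithms of the ratios in (ii), tend to zero. Two such choices differ by an integer combination of $i\pi^2$ and the $i\pi b_e$. Differentiation gives
\begin{equation}\label{dV}
dV=\ell\cdot db+\sum_jf_j\,d\log g_j .
\end{equation}
Here $\ell$ satisfies (\ref{twist}), each $f_j$ is a linear combination of those errors and logarithms, and each $g_j$ is one of $e^{i\kappa_c}$, $\sin\alpha_c$, $x_p$, $t_v$. Let $\mathcal C_e(u)$ be the set of limits of
\[
V-M(b-b^0)^2+iu\cdot b\pmod{i\pi^2}
\]
at the limit points for the cut $e$ that satisfy $b\in U$ and $\ell=2M(b-b^0)-iu$.

\begin{lemma}\label{sard}
Each set $\mathcal C_e(u)$ is finite. Moreover, the limits $(b,\ell,V)$ are covered by countably many connected complex manifolds $\Sigma$ of limit points, each carrying a holomorphic function $V$ with $dV=\ell\cdot db$.
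\end{lemma}

\begin{proof}
The numbers $e^{i\kappa_c}$, $e^{i\alpha_c}$, $e^{ib_e/2}$, $x_p$, $t_v$ range over a smooth algebraic variety. Choose a smooth compactification with normal crossing boundary on which the following functions extend as maps to $\mathbb P^1$:
\begin{itemize}
\item the functions $e^{ib_e/2}$ and $e^{2\ell_e}$;
\item the exponentials of $i$ times the errors in (i), and the ratios in (ii);
\item the ratios $\sin(\sum_{c'\in v}\alpha_{c'})/\sin\alpha_c$ for $c\in v$, which control (iii).
\end{itemize}
The limit points are then the images of the points of an algebraic subset $B$.

Near a point of $B$, the form (\ref{dV}) is closed and has logarithmic poles. Its residue along a boundary component is constant, since the form is closed. The residue is also a combination of the $f_j$, which vanish at the point. Hence it is zero, and $V$ extends holomorphically.

The second term of (\ref{dV}) restricts to zero on the strata of $B$. To see this, write $g_j$ as a unit times $\prod_kw_k^{n_{jk}}$, where the $w_k$ define the boundary components. Then $\sum_jn_{jk}f_j=w_kr_k$ with $r_k$ holomorphic, and on each stratum either $w_k$ or $r_k$ vanishes identically. So $dV=\ell\cdot db$ on the strata. Dividing them into pieces on which $(b,\ell)$ has constant rank gives the manifolds $\Sigma$.

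For fixed $u$, the function $V-M(b-b^0)^2+iu\cdot b$ is locally constant on the analytic subset of $B$ where $\ell=2M(b-b^0)-iu$. The part of this subset over $U$ is compact, and $\ell$ is bounded on it. So the function takes finitely many values modulo $i\pi^2$.
\end{proof}

\subsection{An integral formula}
Fix $c_0=\Phi^*-1$. We call a term \textit{negligible} if it is $O(N^Ce^{c_0/\hbar})$ for some $C$. For each large integer $R$ we will construct a complex manifold $Y$, a holomorphic function $T:Y\to\C/2\pi^2i\Z$, a holomorphic form $\Omega$ of top degree and a compact chain $\Xi$. They do not depend on $N$, and
\begin{equation}\label{integral}
F_N(u)=N^{r}\int_\Xi e^{T/\hbar}\,\Omega+\text{negligible},\qquad \re T\leq c_0\ \text{ on }\partial\Xi,
\end{equation}
for some integer $r$.

The summation variables $(k,\beta)$ range over an affine lattice. Translate them by a fixed vector and multiply by $\hbar$, to obtain variables $y=(\kappa,b)$ satisfying $\sum_{c\in p}\kappa_c=\pi$ and $\sum_{c\in v}\kappa_c=\sigma_v$. Put $\alpha_c=\theta_c-\kappa_c$. On the support of the sum, the $\kappa_c$ stay below $\pi$ and the $\theta_c$ stay away from $\pi\Z$.

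\smallskip
\textit{Step 1: the smooth factor.} Write $2\sin x$ as $\prod_{|j|\leq R}(x-j\pi)$ times a function whose logarithm is holomorphic for $|x|<(R+1)\pi$. Apply the Euler-Maclaurin formula to this logarithm. Its contribution to a term of $F_N$ has the form $e^{U_R(y)/\hbar}a(y,\hbar)$, where we include $\{\beta_e\}$ in $a$. By Cauchy's estimates, $a$ has an expansion $\sum a_j(y)\hbar^j$ whose $j^{th}$ term and $j^{th}$ remainder are $O_R(j!\,(\hbar/cR)^j)$. Here $c>0$ does not depend on $R$, and $U_R$ and the $a_j$ are holomorphic for $|y|<cR$.

Put $\hat a(y,w)=\sum a_j(y)w^j/j!$. For fixed $\varrho$ and large $R$, truncation at $j\approx\varrho/\hbar$ gives
\[
a(y,\hbar)=\frac1{\pi\hbar}\iint_{\eta_1^2+\eta_2^2\leq\varrho}\hat a(y,\eta_1^2+\eta_2^2)\,e^{-(\eta_1^2+\eta_2^2)/\hbar}\,d\eta+O(N^Ce^{-\varrho/\hbar}).
\]

\textit{Step 2: the linear factors.} These multiply to quotients of Gamma functions. For $\{m\}\cdots\{m-k+1\}$ we obtain, up to sign and a power of $\hbar$,
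\[
\frac{\Gamma(m+1-jN)}{\Gamma(m-k+1-jN)}\quad(j\pi<\theta_c),\qquad
\frac{\Gamma(jN-m+k)}{\Gamma(jN-m)}\quad(j\pi>\theta_c).
\]
For $1/\{k\}!$ we obtain $\Gamma(1-jN)/\Gamma(k+1-jN)$ when $j\leq0$, and $\Gamma(jN-k)/\Gamma(jN)$ when $j>0$. All the numerators have positive arguments. Represent each Gamma function other than $\Gamma(1)$ by the integral of Euler or of Hankel:
\[
\Gamma\Big(\frac L\hbar+z\Big)=\hbar^{-L/\hbar-z}\int e^{(L\tau-e^\tau)/\hbar+z\tau}d\tau,\qquad
\frac1{\Gamma(\frac L\hbar+z)}=\frac{\hbar^{L/\hbar+z-1}}{2\pi i}\int e^{(e^\tau-L\tau)/\hbar+(1-z)\tau}d\tau .
\]
The powers of $\hbar$ cancel up to a fixed integer power. The exponent becomes $T/\hbar$, where
\[
T=U_R(y)-M(b-b^0)^2+iu\cdot b-\eta_1^2-\eta_2^2+\sum_j\pm\big(e^{\tau_j}-L_j(y)\tau_j\big)
\]
and the $L_j$ are real affine functions.

At each corner, all but two of the $L_j$ are positive near the support. For these we use the contours of steepest descent. Their critical values combine with $U_R$ into a function independent of $R$. One exception is a factor $1/\Gamma(m_c-k_c+1-jN)$, for which we use a fixed Hankel contour. The other is $1/\Gamma(k_c+1)$. Since $k_c$ is an integer, we can use for it the segment
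\[
\tau=r(\kappa_c)+i\phi_c,\qquad 0\leq\phi_c\leq2\pi,
\]
with any function $r$. This integral vanishes for $k_c<0$. So we may extend the sum to slightly negative $\kappa_c$ and cut it off smoothly there. Take $r\leq0$, with $r=0$ for $\kappa_c\geq0$, and with $r$ very negative where this cutoff varies.

On the resulting chain $\re T$ has an upper bound independent of $R$, $M$, $\varrho$ and $r$. We choose $M$, $\varrho$ and $r$, independently of $R$, so that $\re T<c_0-1$ wherever a cutoff varies and on the boundary of the $\eta$-disk.

\smallskip
\textit{Step 3: Poisson summation.} Poisson summation replaces the sum over $y$ by a sum of integrals indexed by the dual lattice. The mode $\nu$ adds $2\pi i\nu(y)$ to $T$. Translating the variable $\tau$ of $1/\Gamma(k_c+1)$ by $2\pi i$ has the same effect on the integrand as subtracting $k_c$ from $\nu$. We identify the spaces of the different modes accordingly. The faces $\phi_c=0$ and $\phi_c=2\pi$ then cancel in pairs, and the frequency $\varpi=2\pi\,d\nu-\sum\phi_c\,d\kappa_c$ is well defined on the chain.

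Move $y$ to $y+i\epsilon\varpi/(1+|\varpi|)$, where $\epsilon>0$ is small. By Stokes' theorem the sum changes only by integrals over the region where the cutoffs vary. These are negligible, and integration by parts in $\re y$ shows that so is their sum. On the new chain $\re T$ tends to $-\infty$ at least linearly in every noncompact direction. We keep the compact part where $\re T\geq c_0$, lowering the level slightly if it is not a regular value. This gives (\ref{integral}).

\smallskip
\textit{Step 4: adding divisors.} Let $v$ have three inner corners. Choose one variable at each of them, belonging to $L=\pm(\alpha_c-j_c\pi)$. We call the triple \textit{balanced} if $\sum_cj_c=1$. For a balanced triple put $w=e^{\tau_1}$. Since $\sum_{c\in v}\alpha_c=\pi$, the function $T$ is holomorphic in $w$, $\tau_2-\tau_1$ and $\tau_3-\tau_1$, including at $w=0$. Since $\sum_{c\in v}(m_c-k_c)=N-1$, the form $\Omega$ depends on $w$ only through $w\,d\tau_1=dw$.

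So we may divide by the simultaneous translations of balanced triples by $2\pi i$, and add the divisor $w=0$ for each of them. We do this for every such vertex, in its own variables. The result is the manifold $Y$.

We give the $\tau$ directions the Euclidean metric, with one change. For a balanced triple let $\mathsf a$ be the largest of its three numbers $\re\tau$. Let $\mathsf b$ be the minimum of $0$ and of $\re\tau$ over the other variables belonging to the $\alpha_c$ at that vertex. Where $\mathsf a<\mathsf b$, multiply lengths in the diagonal direction of the triple by $e^{\mathsf a-\mathsf b}$. At a given vertex these regions are disjoint, and the metric extends over $w=0$ and is complete. Let $\mathsf d$ be one plus the distance from a base point with $\re\tau=0$ in the same component.

\subsection{Analytic continuation}

\begin{lemma}\label{continuation}
Let $M$ be large. The function $\mathcal G$ continues analytically along every path in $\re t>c_0$ that starts far to the right and avoids $\mathcal C_e(u)$.
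\end{lemma}

\begin{proof}
Let $\mathcal K$ be a compact neighborhood of the path, contained in $\re t>c_0$ and disjoint from $\mathcal C_e(u)$. We claim that there are $\delta>0$, independent of $R$, and $\delta_R>0$, such that no point of $Y$ with $T\in\mathcal K$ satisfies
\begin{equation}\label{small}
(1+|y|)\,|\partial_yT|+|\eta|<\delta,\qquad \mathsf d\,\|\partial_\tau T\|<\delta_R .
\end{equation}
Otherwise there is a sequence of such points with $\delta\to0$, in which $\delta_R$ is as small as we like for the current value of $R$. We may move the points slightly off the added divisors. Then the differences $e^{\tau_j}-L_j(y)$ are as small as we like.

We first bound $b$. Consider the vector field $X=\im y\cdot\partial_{\im y}+\re\tau\cdot\partial_{\re\tau}$. We have
\[
(1-X)\re(e^\tau-L\tau)=(1-\re\tau)\re e^\tau ,
\]
which is a continuous function of $e^\tau\in\C$. So we may replace each $e^{\tau_j}$ by $L_j(y)$ in $(1-X)\re T$. Then (\ref{BW}) gives
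\[
\re T=\Phi(y)-M|b-b^0|^2+X\re T+o(1).
\]
The $\tau$ part of $X$ has norm $O_R(\mathsf d)$, since $\mathsf ae^{\mathsf a}$ is bounded for $\mathsf a<0$. Hence $X\re T\to0$ by (\ref{small}). The function $\Phi$ is bounded and $\re T>c_0$. So for large $M$ the angles converge, along a subsequence, to a point of $U$.

Next we construct the data of Definition \ref{limitpoint}. For each $\kappa_c$ and $\alpha_c$, take the nearest multiple of $\pi$ and the variable $\tau_j$ that belongs to it. Move that angle slightly, so that $L_j=e^{\tau_j}$ holds exactly. Then (i) holds. The derivatives of $T$ in $\kappa$ tend to zero. This gives (ii), with $\log x_p$ and $\log t_v$ as the Lagrange multipliers. The derivatives in $b$ give (iv), with $\ell=2M(b-b^0)-iu$. Condition (iii) follows from (i) unless all three $\sin\alpha_c$ at a vertex are small. In that case the three variables form a balanced triple. The derivative of $T$ along its diagonal is $\sum\alpha_c-\pi$, and that vector has length comparable to $\max|\sin\alpha_c|$. So (iii) follows from (\ref{small}). Finally,
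\[
T=V-M(b-b^0)^2+iu\cdot b+o(1)\pmod{i\pi^2}.
\]
Thus $\mathcal K$ meets $\mathcal C_e(u)$. This contradiction proves the claim.

By the claim and a partition of unity, there is a vector field over $\mathcal K$ on which $dT=1$. Its components in $y$, $\eta$ and $\tau$ are $O((1+|y|)/\delta)$, $O(1/\delta)$ and $O(\mathsf d/\delta_R)$. Take an isotopy of the cylinder $\C/2\pi^2i\Z$, supported in $\mathcal K$, that moves a point along the path. Lift it to $Y$ by means of this field, and apply the lift to $\Xi$. The coordinates $y$ and $\eta$ remain in a bounded set independent of $R$. We now choose $R$ so large that $U_R$ and $\hat a$ are holomorphic on that set. The lift exists for the whole time because the metric is complete, and it fixes $\partial\Xi$.

The negligible terms in (\ref{integral}) contribute a function holomorphic for $\re t>c_0$. The factor $N^r$ only differentiates or integrates in $t$. Apart from these, $\mathcal G(t)$ is
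\[
\int_\Xi\frac{\Omega}{e^{(t-T)/\pi}-1}.
\]
The moving chain avoids the moving pole, so it provides the continuation.
\end{proof}

We will use the following consequence of the inequalities of Remez \cite{BG} and Bernstein-Walsh, applied on small subcubes.
\begin{enumerate}
\item[(R)] Let $g_N$ be trigonometric polynomials of degree $O(N)$. Suppose that $|g_N|\leq1$ on subsets of a fixed real cube whose relative measure tends to $1$. Then $|g_N|\leq e^{o(N)}$ at all complex points within distance $o(1)$ of the cube.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{regular}]
The manifolds $\Sigma$ of Lemma \ref{sard} are isotropic, so their dimension is at most $|\E|$. Map each of them to $u$-space by $iu=2M(b-b^0)-\ell$. For almost every real $u$, all preimages of $u$ lie on manifolds of dimension $|\E|$, at points where this map is a local isomorphism. Each element of $\mathcal C_e(u)$ is then the value of a holomorphic germ $T(u)$ with $dT=ib\cdot du$. These germs belong to countably many functions. After discarding another null set, two germs with the same value modulo $i\pi^2$ agree identically modulo $i\pi^2$. In that case they have the same $b(u)$ and $\ell(u)$.

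Suppose that all points of a manifold $\Sigma$ of dimension $|\E|$ define patterns. The circles $g_p$ determine $(b,\ell)$ up to a discrete ambiguity. So the map from $\Sigma$ to the variety of systems $(g_p)$ is open, and the nongeneric patterns form a proper analytic subset of $\Sigma$. We also discard the values of $u$ that come from these subsets.

Take any remaining $u$, and suppose that $t_0=\limsup\hbar\log|F_N(u)|>\Phi^*$. Then $\mathcal G$ has a singular point $t_*$ with real part $t_0$. By Lemmas \ref{sard} and \ref{continuation}, $t_*\in\mathcal C_e(u)$ for every cut $e$. The corresponding germs of $\Sigma$ coincide, so their points are limit points for every cut. By Lemma \ref{closing} they define patterns, and the pattern over $u$ is generic. By Lemma \ref{convergence}, the data for the cut $e_0$ converge to the angles of this pattern. Now (\ref{BW}) gives
\[
t_0=\Phi-M|b-b^0|^2\leq\Phi^*,
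\]
a contradiction.

Thus $\limsup\hbar\log|F_N(u)|\leq\Phi^*$ for almost every $u$. Up to a factor of modulus one, $F_N$ is a trigonometric polynomial of degree $O(N)$ in $u$. By (R) the bound is uniform in $u$. Hence it holds for the Fourier coefficients of $F_N$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Take $\Phi^*<\Vol P$ from Lemma \ref{geometricgap}. All angles below lie in the neighborhood given by that lemma.

We first show that Proposition \ref{regular} remains true if some $\sigma_v$ equal $0$ or $\pi$, provided that all $\sin b^0_e$ and $\sin\theta_c$ are nonzero. Fix a small $\epsilon>0$ and order the vertices. At the $j^{th}$ vertex, apply Proposition \ref{push} until $s_v$ is at distance at least $3^{-j}\epsilon N$ from $0$ and from $n$. The later vertices change this $s_v$ by at most half of that amount, up to a bounded error. We have now written $Z_e(\beta)$ as a combination of values whose angles lie in a compact set of regular points. They belong to finitely many classes, none with an integer entry. The coefficients have total modulus $\exp(O(\epsilon\log\frac1\epsilon)N)$. Apply Proposition \ref{regular} and let $\epsilon\to0$.

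Now take the sequence in the theorem. It differs from a sequence $\beta^0$ of integer colorings by bounded complex cycles. For $w$ in a small cube about $0$ in the space of real cycles, put
\[
g_N(w)=Z_e(\beta^0+w/\hbar).
\]
The numbers $s_v$ do not depend on $w$, so (\ref{statesum}) shows that $g_N$ is a trigonometric polynomial of degree $O(N)$. Every edge lies on a cycle. Hence, outside finitely many hyperplanes, $b^*+w$ has all $\sin b_e$ and $\sin\theta_c$ nonzero.

Fix $\epsilon>0$ and a compact subset of the cube that misses these hyperplanes. For almost every class $\gamma$, the previous step shows that $|g_N(w)|\leq e^{(\Phi^*+\epsilon)/\hbar}$ for large $N$, at all $w$ in the compact set that give this class. Integrate over $\gamma$ and use dominated convergence. It follows that the inequality holds on subsets of the cube whose relative measure tends to $1$. By (R), $\limsup\hbar\log|Z_e(\beta)|\leq\Phi^*$.
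\end{proof}

\section{Application to highly twisted links}\label{applications}

In this section we prove Theorem \ref{main}. We cut $\Gamma$ at an edge that is not a twist edge. Given a polynomial $X_e$ for each twist edge, write $[X_1,\dots,X_d]$ for the coefficient of $\prod_{p\text{ inner}}x_p^n$ in their product. We call a quantity \textit{small} if it is $O(e^{(\Vol P-c)/\hbar})$ with $c>0$ independent of the numbers $a_e$.

\subsection{Twist regions}
Let a twist edge run from $v$ to $v'$. Denote the variables of the faces along it by $x_L,x_R$, and those of the faces at its ends by $x_B,x_T$. Give the two other edges at $v$ the outgoing color $\varepsilon$, and those at $v'$ the outgoing color $-\varepsilon$. The twist edge has a color $\beta=n-2s-2\varepsilon$ with $0\leq s\leq n$. Put
\[
X(\beta,\varepsilon)=Q_vQ_{v'},\qquad
\mathcal T_e(\varepsilon)=\sum_{s=0}^n\zeta^{a_e\beta^2/4}\,\frac{N\{\beta\}}{2\sin\pi\beta}\,X(\beta,\varepsilon).
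\]
These polynomials are symmetric in $x_L$ and $x_R$. Note that $\sin\pi\beta$ does not depend on $s$.

\begin{lemma}\label{twistlemma}
If $2\varepsilon\in\Z$ and $0<|\beta|<N$, then $X(\beta,\varepsilon)=X(-\beta,\varepsilon)$ whenever both sides are defined. Hence the terms $s$ and $n-s$ of $\mathcal T_e$ together are holomorphic at $\varepsilon=0$. Moreover,
\[
|\langle L\rangle_N|=\big|[\mathcal T_1(0),\dots,\mathcal T_d(0)]\big| .
\]
\end{lemma}

\begin{proof}
The Casimir of the two legs at $v$ acts on functions of $x_B$ by a difference operator. Its coefficients are Laurent polynomials that are entire in $\varepsilon$. By Lemma \ref{invariant}(1), $Q_v$ is an eigenfunction with eigenvalue $\cos\hbar\beta$. For generic $\varepsilon$ it has degree exactly $s$ in $x_B$. So the operator preserves the polynomials of degree at most $n$, and acts on them by a matrix $\mathsf C_\varepsilon$ entire in $\varepsilon$.

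In the same way $Q_{v'}$ is a left eigenvector, for the pairing that sets $x_T=x_B$ and takes the coefficient of $x_B^n$. By (\ref{sines}), the pairing of $Q_v$ with $Q_{v'}$ is the theta coefficient
\[
\qb{s+\beta}{s}\qb{n-s-\beta}{n-s}=\frac{2\sin\pi\beta}{N\{\beta\}} .
\]
Thus, for every polynomial $f$,
\[
\sum_sf(\cos\hbar\beta)\,\frac{N\{\beta\}}{2\sin\pi\beta}\,X(\beta,\varepsilon)=f(\mathsf C_\varepsilon).
\]
The right side has no poles in $\varepsilon$. This gives the first two assertions.

The same computation shows that the $s^{th}$ term, with $f=1$, represents $N$ times the projector onto a summand in (Q3). Hence $(x_Bx_T)^{-n/2}\mathcal T_e(0)/N$ is the matrix of the twist region, up to a factor of modulus one. Call a choice of heights modulo $N$ \textit{deficient} at $e$ if the residues on the four legs add up to less than $2n$. Then Lemma \ref{invariant}(2) applies to $v$ or to $v'$, so every term of $\mathcal T_e$ vanishes. Now (Q1) and the proof of Theorem \ref{expansion} give the last formula.
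\end{proof}

Write $\mathcal T_e^s$ for the sum of the terms with index in $\{s,n-s\}$, evaluated at $\varepsilon=0$.

\begin{lemma}\label{far}
Fix $\delta>0$. The numbers $[\mathcal T_1^{s_1},\dots,\mathcal T_d^{s_d}]$ with $\max_e\hbar|n-2s_e|\geq\delta$ are uniformly small.
\end{lemma}

\begin{proof}
The perturbations by $\varepsilon$ at different twist regions do not match along the edges, so we first replace them by a cycle. Choose a real cycle $\gamma$ that is nonzero on each twist edge. Add $\varepsilon\gamma$ to the integer colorings under consideration. Let $Y_e(\varepsilon)$ be the sum of $\zeta^{a_e\beta^2/4}\{\beta\}Q_vQ_{v'}$ over $s\in\{s_e,n-s_e\}$. By Lemma \ref{twistlemma}, $Y_e(0)=0$.

The derivative $Y_e'(0)$ is linear in the values of $\gamma$ on the four legs, and it vanishes at deficient heights. Since $Y_e(0)=0$, its matrix is an endomorphism of $V_0\otimes V_0$. By (Q4) this matrix is symmetric in $x_L$ and $x_R$. Exchanging these variables exchanges the values of $\gamma$ on the left and right legs. So we may replace those values by their averages without changing the matrix. Therefore $Y_e'(0)$ can be replaced by $\pm(2\pi\gamma_e/N)\mathcal T_e^{s_e}$ inside the bracket.

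It follows that $[\mathcal T_1^{s_1},\dots,\mathcal T_d^{s_d}]$ is $O(N^d)$ times the coefficient of $\varepsilon^d$ in $[Y_1(\varepsilon),\dots,Y_d(\varepsilon)]$. For $|\varepsilon|=1$, the latter is a combination, with bounded coefficients, of at most $2^d$ values of $Z$ at colorings. Cauchy's estimate, Theorem \ref{gap} and compactness finish the proof.
\end{proof}

\subsection{The middle colors}
Let $b$ be real, close to zero and supported on the twist edges. By Rivin's theorem \cite{Ri2}, $P$ deforms to a convex ideal polyhedron $P(b)$ with dihedral angles $\theta_c$.

\begin{lemma}\label{near}
For $\hbar\beta$ near zero and bounded complex $\varepsilon$, we have
\[
[X(\beta_1,\varepsilon_1),\dots,X(\beta_d,\varepsilon_d)]=g_N(\varepsilon)\big(Z_0(\beta,\varepsilon)+\text{small}\big).
\]
Here $g_N$ is entire, has polynomial growth in $N$, and satisfies $g_N(0)=1$. The function $Z_0$ is holomorphic and even in each $\beta_e$. With $b=\hbar\beta$ in a fixed complex polydisk,
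\[
Z_0(\beta,\varepsilon)\sim N^{(3-3d)/2}\,\mathsf A(b,\varepsilon)\,e^{W(b)/\hbar},\qquad \mathsf A\neq0 .
\]
The function $W$ is holomorphic and even in each $b_e$. For real $b$ it equals $\Vol P(b)$, and
\begin{equation}\label{schlafli}
2\,\partial_eW=\log\frac{h_{v',e}}{h_{v,e}}=-q_e(b)\,b_e,\qquad q_e(0)>0,
\end{equation}
with $q_e$ holomorphic.
\end{lemma}

\begin{proof}
The bracket is the sum (\ref{statesum}) with perturbed parameters $m_c$. At each end of the cut there is one inner corner, which contributes $\qb{s_v\pm\varepsilon_e}{s_v}$. Let $g_N$ be the product of these two factors at $s_v=\lfloor N/2\rfloor$, and divide by it. For the moment we also allow real $\varepsilon$ with $\hbar\varepsilon$ near zero.

Each term is $O(N^Ce^{\mathsf V/\hbar})$, where $\mathsf V$ is continuous in $(\hbar k,\hbar\beta,\hbar\varepsilon)$. At $\hbar\beta=\hbar\varepsilon=0$,
\[
\mathsf V=\sum_c\big(\Lambda(\kappa_c)+\Lambda(\tfrac\pi2-\kappa_c)\big),
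\]
which is strictly concave on the summation polytope.

Put the vertex of $P$ belonging to the cut at infinity. Exactly four faces become lines. At each remaining corner, let $r_p$ and $r_v$ be the two radii and put $\kappa_c=\arctan(r_v/r_p)$. These angles give a point of the polytope with $0<\kappa_c<\pi/2$. It is a critical point, because $\partial\mathsf V/\partial\kappa_c=\log r_p-\log r_v$. So it is the unique maximum. The value there is $\Vol P$, by the formula for the volume of a cone over a cyclic polygon \cite{Ri1}.

For parameters near zero, the terms outside a fixed neighborhood of this point are small. Inside it the terms are values of holomorphic functions with the usual Euler-Maclaurin asymptotics. Poisson summation replaces their sum by an integral, up to a small error. Let $Z_0$ be this integral. It is holomorphic in $(\beta,\varepsilon)$, and the saddle point method applies to it.

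If there are $I$ inner corners, then $I-2$ binomials contribute $N^{-1/2}$ each and $I-3d+1$ variables contribute $N^{1/2}$ each. This gives the power of $N$. For real $b$ the critical point consists of the angles of $P(b)$, and $\sum_c\Lambda(\theta_c)=0$. So $W=\Vol P(b)$. Schl\"afli's formula $dW=-\sum_c\log\lambda_c\,d\theta_c$ gives the first equality in (\ref{schlafli}). By (\ref{side}), $q_e(0)=h_{p,e}/h_{v,e}>0$.

It remains to make $Z_0$ even. Let $\Delta$ be the change in $Z_0$ when one $\beta_e$ changes sign. Divide $\Delta$ by the exponential of the constant and linear terms of the critical value. By Schl\"afli's formula these terms do not involve $\beta$. On a polydisk of radius $\delta N$, the quotient is $O(e^{C\delta^2N})$. By Lemma \ref{twistlemma}, it is $O(e^{-cN})$ at the points
\[
\varepsilon\in(\tfrac12+\Z)^d,\qquad\beta\in(n+1+2\Z)^d,
\]
with $c$ independent of $\delta$. Interpolate at those points that lie in the polydisk of radius $\delta'N$. On that polydisk the interpolating polynomial is $O(e^{(C\delta'-c)N})$, and Cauchy's remainder is $O(e^{C\delta^2N}(C\delta'/\delta)^{\delta'N})$. Take $\delta'/\delta$ small and then $\delta$ small. Both bounds decay exponentially. Hence $W$ is even, and we may replace $Z_0$ by its average over all changes of sign.
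\end{proof}

For $\nu\in\R^d$ define
\[
\Psi_\nu(b)=W(b)+\sum_e\Big(\frac{ia_eb_e^2}{4}+i\pi\nu_eb_e\Big).
\]
By (\ref{schlafli}), its critical points satisfy
\begin{equation}\label{critical}
b_e=\frac{2\pi i\nu_e}{q_e(b)-ia_e}.
\end{equation}
Suppose that the $|a_e|$ are large and the $|\nu_e/a_e|$ are close to zero. Then (\ref{critical}) has a unique solution $b^\nu$ near zero by the contraction principle, and it is nondegenerate. Write $\mathbf 1=(1,\dots,1)$.

\begin{lemma}\label{filling}
If all $|a_e|$ are large, then $L$ is hyperbolic and $\re\Psi_{\mathbf 1}(b^{\mathbf 1})=\frac12\Vol(S^3\setminus L)$.
\end{lemma}

\begin{proof}
Glue two copies of $P(b)$ as in Theorem \ref{augmented}. The angles at the two triangles of a twist edge are supplementary and symmetric, so we get a hyperbolic structure of volume $2W(b)$ on the augmented link complement. At an ideal vertex that does not belong to a twist edge, the two white sides of the link are parallel. So the cusps of the strands remain complete. At a twist edge the link is an isosceles trapezoid. There the logarithmic holonomies of $\mathbf s$ and $\mathbf w$ are $ib_e$ and $w_e=2\partial_eW$, by (\ref{schlafli}).

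By \cite{NZ}, the $b_e$ are holomorphic coordinates on the deformations that keep the strand cusps complete, and the $w_e$ are holomorphic. So $w_e=2\partial_eW$ for complex $b$ as well. Again by \cite{NZ}, each cusp contributes to $d\Vol$ a constant multiple of
\[
\im b_e\,d\im w_e+\re w_e\,d\re b_e .
\]
The real deformations show that the constant is $1$. Hence
\[
\Vol=2\re W+\sum_e\im b_e\,\im w_e .
\]

The critical point equations of $\Psi_{\mathbf 1}$ are $w_e+a_e\,ib_e=-2\pi i$. These are the filling equations for $L$, or for its mirror image under the opposite sign convention. By Thurston's Dehn filling theorem their solution near zero is the complete hyperbolic structure. At that point $\im w_e=-a_e\re b_e-2\pi$, and the last display becomes $2\re\Psi_{\mathbf 1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each $d$ there are finitely many graphs $\Gamma$, so we may fix one. Let $\delta>0$ be close to zero. Take an even smooth cutoff in each variable $\hbar(n-2s_e)$, supported in $[-\delta,\delta]$ and equal to $1$ on the middle half. By Lemmas \ref{twistlemma} and \ref{far}, inserting these cutoffs in $[\mathcal T_1(0),\dots,\mathcal T_d(0)]$ makes a small error. The truncated sum is holomorphic in $\varepsilon$. So its value at zero is its mean over the torus $|\varepsilon_e|=1/10$.

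On this torus apply Lemma \ref{near} and Poisson summation over $\beta_e\in\beta_e^0+2\Z$, where $\beta_e^0=n-2\varepsilon_e$. Where a cutoff varies we have $W\leq\Vol P-c\delta^2$. So the shift of contours by $2\varepsilon$ makes only a small error, and we obtain
\begin{equation}\label{modes}
g_N(\varepsilon)\sum_{\nu\in\Z^d}\ \prod_e\frac{Ne^{-i\pi\nu_e\beta_e^0}}{4\sin\pi\beta_e^0}\;J_\nu(\varepsilon),\qquad
J_\nu(\varepsilon)=\int Z_0(\beta,\varepsilon)\prod_e\{\beta_e\}\,\zeta^{a_e\beta_e^2/4}e^{i\pi\nu_e\beta_e}\,d\beta .
\end{equation}
The integral is over real $\beta$ and includes the cutoffs. Since $Z_0$ is even and $\{\beta_e\}$ is odd, $J_\nu$ is odd in each $\nu_e$. In particular it vanishes if some $\nu_e=0$.

Fix $\delta'\ll\delta$. First consider the modes with $|\nu_e|>\delta'|a_e|$ for some $e$. For real $x$ put $f_e=a_ex_e/2+\pi\nu_e$. Move the contour to $b=x+i\epsilon f/(1+|f|)$, where $\epsilon\ll\delta'$. On it
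\[
\re\Psi_\nu\leq W(x)+C\epsilon^2-\frac{\epsilon|f|^2}{1+|f|}.
\]
If $|f|<1$ and the $|a_e|$ are large, then $|x|\geq\delta'$. So the right side is everywhere at most $\Vol P-c$, with $c>0$ independent of the $a_e$. These modes have a small sum. The terms coming from the cutoffs are summed by integration by parts.

Finitely many modes remain. For each of them move the contour to $\im b=\im b^\nu$. By (\ref{critical}), $a_e\im b_e^\nu=O(\delta')$, so the cutoffs again cause small errors. On the new contour $\re W$ is strictly concave in $\re b$, and the rest of $\re\Psi_\nu$ is affine. Hence $b^\nu$ is the unique maximum of $\re\Psi_\nu$, and the saddle point method applies. Treating $\nu$ as a real parameter, we have
\[
\frac{\partial}{\partial\nu_e}\re\Psi_\nu(b^\nu)=-\pi\im b_e^\nu=-\frac{2\pi^2\nu_e\re q_e}{|q_e-ia_e|^2}.
\]
So the exponent strictly decreases as any $|\nu_e|$ increases. The modes with all $\nu_e=\pm1$ dominate the other nonzero modes. Their exponent tends to $\Vol P$ as all $|a_e|\to\infty$, so for large $|a_e|$ they also dominate every small error.

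In (\ref{modes}) the sum over these $2^d$ modes cancels the denominators and leaves
\[
(-iN/2)^d\,g_N(\varepsilon)\,J_{\mathbf 1}(\varepsilon).
\]
This is holomorphic in $\varepsilon$, with mean $(-iN/2)^dJ_{\mathbf 1}(0)$. Its amplitude at the saddle point is nonzero, because each $b_e^{\mathbf 1}$ is nonzero and close to zero. The integral over $\beta$ contributes $N^{d/2}$. Hence the power of $N$ is
\[
d+\frac d2+\frac{3-3d}{2}=\frac32 .
\]
By Lemma \ref{filling}, the exponential factor has modulus $\exp\big(N\Vol(S^3\setminus L)/2\pi\big)$.
\end{proof}

\end{document}
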